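\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\K}{\mathcal K}
\newcommand{\D}{\mathcal D}
\newcommand{\HH}{\mathcal H}
\newcommand{\EE}{\mathcal E}
\newcommand{\G}{\mathsf G}
\newcommand{\bs}{\mathbf s}
\newcommand{\ind}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\tPsi}{\widetilde\Psi}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\pv}{pv}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{lemma}[Th]{Lemma}
\newtheorem{prop}[Th]{Proposition}
\newtheorem{corol}[Th]{Corollary}
\theoremstyle{remark}
\newtheorem{Rq}{Remark}

\title[Occupation numbers of trapped impenetrable bosons]{Largest occupation numbers of impenetrable bosons in a trap: Asymptotics, spectral gap and applications}
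\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Tonks--Girardeau gas, one-body density matrix, largest eigenvalue, Fisher--Hartwig asymptotics}

\begin{document}

\begin{abstract}
Let $\gamma_N$ be the one-body density matrix of the ground state of $N$ impenetrable bosons on the line, confined by a smooth potential $V$. Its eigenvalues $\lambda_k(\gamma_N)$ are the occupation numbers of the gas. We study them as $N\to\infty$, when the particles fill a single interval.

We prove that $N^{-1/2}\gamma_N$ converges to an explicit kernel with a singularity of order $|x-y|^{-1/2}$, both pointwise off the diagonal and in operator norm. Hence $\lambda_k(\gamma_N)\sim a_k\sqrt N$, with $a_1>a_2\ge\dots>0$. For the harmonic trap these asymptotics were predicted by Forrester, Frankel, Garoni and Witte. For a general trap, the kernel is the one that Brun and Dubail obtained heuristically from conformal field theory.

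The passage from kernels to eigenvalues follows the treatment of long memory Toeplitz matrices by Merlev\`ede, Najim and Tian. We supply the two inputs that it needs: a bound on the harmonic density matrix which is uniform near the diagonal and the edges, and an approximation of the ground state in a general trap by an explicit modification of the Gaussian unitary ensemble, with error $O(1/N)$ in norm.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{The model.}
The Tonks--Girardeau gas consists of $N$ bosons on the line with Hamiltonian
$$\sum_{i=1}^N\big(-\hbar^2\partial_{x_i}^2+V(x_i)\big),$$
acting on symmetric functions which vanish whenever two coordinates agree. Girardeau \cite{Gir} observed that its ground state is $|\Psi_N|$, where
$$\Psi_N(x_1,\dots,x_N)=\frac1{\sqrt{N!}}\det\big(\varphi_j(x_i)\big)_{i,j\le N}$$
and $\varphi_1,\dots,\varphi_N$ are the first normalized eigenfunctions of $-\hbar^2\partial^2+V$. The \emph{one-body density matrix} is the operator on $L^2(\R)$ with kernel
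\begin{equation}\label{eq:gamma}
\gamma_N(x,y)=N\int_{\R^{N-1}}\big|\Psi_N(x,\bs)\,\Psi_N(y,\bs)\big|\dd\bs .
\end{equation}
It is positive semidefinite with trace $N$. Its eigenvalues $\lambda_1(\gamma_N)\ge\lambda_2(\gamma_N)\ge\cdots$ are the \emph{occupation numbers}. Bose--Einstein condensation, in the sense of Penrose and Onsager \cite{PO}, means that $\lambda_1(\gamma_N)$ is of order $N$. Without the absolute value, \eqref{eq:gamma} would be a projection. With it, the largest eigenvalues are unbounded, and the problem is to find their asymptotics.

The translation invariant case is classical. On a ring, $\gamma_N(x,y)$ is a Toeplitz determinant, and Lenard \cite{Len} showed in 1964 that $\lambda_1(\gamma_N)=O(\sqrt N)$. Dyson conjectured the exact equivalent, see the account in \cite{DIK}. Claeys and Krasovsky \cite{CK} proved it in 2015.

In experiments the gas is trapped. For $V(x)=x^2$, early computations with few particles suggested the growth $N^{0.59}$ \cite{GWT}. Papenbrock \cite{Pap} argued for $\sqrt N$. Forrester, Frankel, Garoni and Witte \cite{FFGW} predicted the limit of $N^{-1/2}\gamma_N(x,y)$ and, from it, the limit of each $N^{-1/2}\lambda_k(\gamma_N)$. In this case $\Psi_N^2$ is the eigenvalue density of the Gaussian unitary ensemble (GUE), and the limit of the kernel at distinct bulk points follows from a theorem of Krasovsky \cite{Kra}. Merging bulk points were studied by Claeys and Fahs \cite{CF}. To deduce the asymptotics of the eigenvalues one must also control the edges, and we are not aware of a reference where this is done.

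For other traps, $\Psi_N^2$ is in general not an orthogonal polynomial ensemble, and the asymptotic theory of Toeplitz and Hankel determinants does not apply. Rigol and Muramatsu \cite{RM} found numerically, on a lattice, that the order $\sqrt N$ does not depend on the shape of the trap. Brun and Dubail \cite{BD} then proposed a formula for the kernel in an arbitrary trap, by a non-rigorous conformal field theory argument. The closest rigorous results known to us are those of Deleporte and Lambert \cite{DL1,DL2}, who proved local universality and a central limit theorem for smooth linear statistics under $\Psi_N^2$. These do not reach \eqref{eq:gamma}, which involves the parity of the number of particles between $x$ and $y$.

In this article we prove the formula of Brun and Dubail and the asymptotics of the occupation numbers, for every smooth trap in which the gas fills one interval with nondegenerate endpoints.

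\subsection*{Description of the main results.}
Let $\varrho$ be the limiting probability density of the particles and $[x_-,x_+]$ its support. Set
\begin{equation}\label{eq:theta}
T=\int_{x_-}^{x_+}\frac{\dd u}{\varrho(u)},\qquad \theta(x)=\frac\pi T\int_{x_-}^{x}\frac{\dd u}{\varrho(u)} .
\end{equation}
With $\G$ the Barnes function, define
\begin{equation}\label{eq:K}
K(x,y)=\frac{\G(3/2)^4}{\sqrt{2T}}\;\frac{\big(\sin\theta(x)\,\sin\theta(y)\big)^{1/4}}{|\cos\theta(x)-\cos\theta(y)|^{1/2}}
\end{equation}
on $(x_-,x_+)^2$, and $K=0$ elsewhere. Theorem \ref{th:kernel} states that $\gamma_N(x,y)\sim\sqrt N K(x,y)$ at distinct points of $(x_-,x_+)$. Theorem \ref{th:eig} states that $N^{-1/2}\gamma_N$ converges in norm to the operator $\K$ with kernel $K$. Consequently
$$\lambda_k(\gamma_N)\sim a_k\sqrt N\qquad\text{and}\qquad\lim_{N\to\infty}\frac{\lambda_2(\gamma_N)}{\lambda_1(\gamma_N)}<1,$$
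where the $a_k$ are the positive eigenvalues of $\K$.

\subsection*{The link with long memory.}
The plan of the proof comes from the work of Merlev\`ede, Najim and Tian on long memory covariance matrices \cite[Section 5]{MNT}, which builds on \cite{BBG}. They view a Toeplitz matrix whose entries decay like $|i-j|^{\rho}$, $-1<\rho<0$, as an integral operator on a fixed interval. After normalization the kernel converges away from the diagonal, and a thin strip around the diagonal has small norm. This gives convergence in operator norm, hence of every eigenvalue. Positivity of the limiting kernel then gives a spectral gap.

We treat $\gamma_N$ as a non-stationary long memory covariance with $\rho=-1/2$. In \cite{MNT} the decay of the entries is an assumption, whereas here it has to be proved. This is done in two steps.

We first show that, after a change of coordinate, $\Psi_N$ is within $O(1/N)$ of the GUE wave function multiplied by the exponential of a quadratic form in the density fluctuations (Theorem \ref{th:state}). The quadratic form is chosen so that the local energy is constant up to $O(N^{-2})$, while the gap above the ground state has order $N^{-1}$. We then prove a uniform bound for the harmonic trap (Proposition \ref{prop:uniform}) and carry it, together with Krasovsky's asymptotics, through the quadratic factor.

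Several tools are borrowed. Wave functions which are Gaussian in the density fluctuations are familiar in physics \cite{RC}. The small shift of the particles in Lemma \ref{lem:shift} goes back to Johansson \cite{Joh}. Changing variables in a Vandermonde determinant and linearizing the resulting quadratic form is Shcherbina's method \cite{Shc}. Loop equations were used down to the microscopic scale in \cite{BMP}, and variance bounds for resolvents such as \eqref{eq:var} appear in \cite{BrD}.

\subsection*{Organization.}
Section \ref{sec:main} contains the assumptions and the statements. Section \ref{sec:appl} gives two further consequences and some open questions. Theorem \ref{th:state} is proved in Section \ref{sec:state}, and Theorems \ref{th:kernel} and \ref{th:eig} in Section \ref{sec:kernel}.

\section{Notations and main theorems}\label{sec:main}

\subsection{Notations and assumptions}
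\subsubsection*{Notations.}
All estimates are meant for $N$ large enough. The positive constants $c,C$ do not depend on $N$, and $O(N^{-\infty})$ means $O(N^{-k})$ for every $k$. We write $\xi(f)$ for the integral of $f$ against a signed measure $\xi$. When a measure appears as an argument of a kernel, that variable is integrated; for instance $B(s,\xi)=\int B(s,t)\,\xi(\mathrm dt)$. Densities are identified with the measures that they define. The first and second divided differences of a smooth function $h$ are denoted by $h^{[1]}(s,t)$ and $h^{[2]}(s,t,u)$, and $sh$ is the function $s\mapsto sh(s)$.

Let $\sigma(s)=\frac1{2\pi}\sqrt{(4-s^2)_+}$ be the semicircle density. Let $\Phi$ be the unit vector of $L^2(\R^N)$ which is a positive multiple of
$$\prod_{i<j}(s_j-s_i)\prod_ie^{-Ns_i^2/4}.$$
The symbols $\P$ and $\E$ refer to the GUE density $\Phi^2$. To a configuration $(s_1,\dots,s_N)$ we attach
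$$\nu=\sum_i\delta_{s_i},\qquad\xi=\nu-N\sigma,\qquad\|\xi\|^2=\int_\R\frac{|\xi(e^{it\,\cdot})|^2}{(1+t^2)^3}\dd t .$$
Fix a smooth $\omega:\R\to[0,1]$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. We shall use the cutoff
$$\chi=\omega\big(R^{-2}\|\xi\|^2-1\big)\prod_i\omega(2|s_i|-5),\qquad R=N^{1/8}.$$
It is a symmetric $C^2$ function of the configuration.

\subsubsection*{Assumptions.} We fix a potential $V$ and a Fermi level $\mu\in\R$.
\begin{enumerate}[leftmargin=*,label={\bf A\arabic*}]
\item\label{A1} (Confinement) $V\in C^\infty(\R)$ and $\liminf_{|x|\to\infty}V(x)>\mu$.
\item\label{A2} (One interval) There are $x_-<x_+$ such that $V<\mu$ on $(x_-,x_+)$, $V>\mu$ outside $[x_-,x_+]$, and $V'(x_\pm)\ne0$.
\item\label{A3} (Scaling) The parameter $\hbar=\hbar_N$ is given by $\pi N\hbar=\int_{x_-}^{x_+}\sqrt{\mu-V}$.
\end{enumerate}
The probability density in \eqref{eq:theta} is $\varrho=(\pi N\hbar)^{-1}\sqrt{(\mu-V)_+}$, which does not depend on $N$.

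\begin{Rq}
The potential need not be convex, even or analytic. It may have several wells, provided that the barriers between them stay below $\mu$.
\end{Rq}

\subsection{Main results}

\begin{Th}\label{th:kernel}
Assume \ref{A1}--\ref{A3}. Then
$$\frac{\gamma_N(x,y)}{\sqrt N}\xrightarrow[N\to\infty]{}K(x,y),$$
uniformly on compact subsets of $\{(x,y)\in(x_-,x_+)^2:x\ne y\}$.
\end{Th}

\begin{Th}\label{th:eig}
Assume \ref{A1}--\ref{A3}. Then $N^{-1/2}\gamma_N\to\K$ in operator norm on $L^2(\R)$. The operator $\K$ is compact, its nonzero eigenvalues form an infinite sequence $a_1>a_2\ge a_3\ge\dots>0$, and
$$\lim_{N\to\infty}\frac{\lambda_k(\gamma_N)}{\sqrt N}=a_k\qquad\text{for every }k\ge1.$$
Moreover, the nonnegative normalized eigenfunction of $\gamma_N$ for $\lambda_1(\gamma_N)$ converges in $L^2(\R)$ to that of $\K$ for $a_1$.
\end{Th}

Both theorems rest on the following description of the ground state. Given an increasing diffeomorphism $\zeta$ of $\R$, define the unit vector $\tPsi_N$ by
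$$\Psi_N(x_1,\dots,x_N)=\tPsi_N\big(\zeta(x_1),\dots,\zeta(x_N)\big)\prod_i\sqrt{\zeta'(x_i)} .$$

\begin{Th}\label{th:state}
Assume \ref{A1}--\ref{A3}. There exist a smooth increasing diffeomorphism $\zeta$ of $\R$, a smooth symmetric kernel $B$ on $\R^2$ and an exponent $p>1$, all independent of $N$, with the following property. Let
\begin{equation}\label{eq:Xi}
\Xi_N=D_N^{-1/2}\,\chi\,e^{B(\xi,\xi)/2}\,\Phi,\qquad D_N=\E\big[\chi^2e^{B(\xi,\xi)}\big].
\end{equation}
Then $\E[(\Xi_N^2/\Phi^2)^p]\le C$ and, for a suitable choice of the sign of $\Psi_N$,
$$\|\tPsi_N-\Xi_N\|_2\le\frac CN,\qquad\|\nabla(\tPsi_N-\Xi_N)\|_2\le C\sqrt N .$$
\end{Th}

\begin{Rq}
The map $\zeta$ transports $\varrho$ to $\sigma$. Up to functions of one variable, $B=\log g^{[1]}$ on $[-2,2]^2$, where $g\circ\zeta=-2\cos\theta$. So the pair factor $x_j-x_i$ of the harmonic ground state is replaced by $\cos\theta(x_i)-\cos\theta(x_j)$.
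\end{Rq}

\subsection{Application to power-law traps}
For a homogeneous potential the scaling of $\hbar$ can be removed.

\begin{corol}\label{cor:power}
Let $\hbar=1$ and $V(x)=x^{2m}$, with $m\ge1$ an integer. Then $\lambda_k(\gamma_N)\sim a_k\sqrt N$ for every $k$, where $a_k$ is the $k$th eigenvalue of \eqref{eq:K} for $\varrho$ proportional to $\sqrt{(1-x^{2m})_+}$. For $m=1$ this kernel is
$$\frac{\G(3/2)^4}{\pi}\,\frac{(1-x^2)^{1/8}(1-y^2)^{1/8}}{|x-y|^{1/2}},\qquad x,y\in(-1,1),$$
as predicted in \cite{FFGW}.
\end{corol}

\begin{proof}
Take $\mu=1$ and let $\hbar_N$ be as in \ref{A3}. A dilation by $\hbar_N^{-1/(m+1)}$ turns $-\partial^2+x^{2m}$ into a multiple of $-\hbar_N^2\partial^2+x^{2m}$. The two density matrices are unitarily equivalent, so Theorem \ref{th:eig} applies. For $m=1$ one has $T=\pi^2/2$ and $\cos\theta(x)=-x$.
\end{proof}

\section{Additional applications and open questions}\label{sec:appl}

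\subsection{Additional applications}
\subsubsection*{The higher occupation numbers do not depend on the trap.}
Let $\hat\varrho$ be the density of the image of $\varrho$ under $u=-2\cos\theta(x)$. After the corresponding unitary change of variable, $\K$ has kernel
\begin{equation}\label{eq:riesz}
c_0\,\frac{\hat\varrho(u)^{1/4}\hat\varrho(v)^{1/4}}{|u-v|^{1/2}},\qquad c_0=\frac{\G(3/2)^4}{\sqrt{2\pi}} .
\end{equation}
If $w\ge0$ is continuous, nonzero and compactly supported, the $k$th eigenvalue of the kernel $w(u)|u-v|^{-1/2}w(v)$ is equivalent to $(2k^{-1}\int w^4)^{1/2}$, see \cite{Wid}. Since $\int\hat\varrho=1$, we get
$$a_k\sim\frac{\G(3/2)^4}{\sqrt{\pi k}}\qquad(k\to\infty)$$
for every trap satisfying \ref{A1} and \ref{A2}.

\subsubsection*{Transfer of GUE estimates.}
Let $(X_1,\dots,X_N)$ have density $\Psi_N^2$. This is the law of the positions for the bosons, and also for free fermions in the same trap. By Theorem \ref{th:state} and H\"older's inequality, every Borel set $E\subset\R^N$ satisfies
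$$\mathrm{Prob}\big((\zeta(X_1),\dots,\zeta(X_N))\in E\big)\le CN^{-2}+C\,\P(E)^{1-1/p}.$$
Any property of the GUE spectrum whose probability tends to one therefore holds for the points $\zeta(X_i)$ with probability tending to one.

\subsection{Open questions}
\subsubsection*{Several intervals.} If $\{V<\mu\}$ is disconnected, two levels near $\mu$ can be exponentially close, and Lemma \ref{lem:gap} fails. We do not know the asymptotics of $\lambda_1(\gamma_N)$ in that case.

\subsubsection*{Finite repulsion.} For the Lieb--Liniger gas, $\lambda_1(\gamma_N)$ is expected to grow with an exponent which depends on the coupling. Our argument needs an explicit reference state and does not cover this model.

\section{Proof of Theorem \ref{th:state}}\label{sec:state}

\subsection{A reminder on the GUE}
We use the following four facts, in which $1\le q<\infty$.
\begin{enumerate}[label=(G\arabic*)]
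\item\label{G1} $|\E\,\xi((-\infty,t])|\le C$ for all $t\in\R$ \cite{GT}.
\item\label{G2} $\P(\max_i|s_i|\ge2+t)\le2Ne^{-Nt^2/2}$ for $t>0$ \cite{HT}.
\item\label{G3} $\|\xi(f)-\E\xi(f)\|_{L^q(\P)}\le C_q\|f'\|_\infty$, by Gaussian concentration \cite[Section 2.3]{AGZ}.
\item\label{G4} For a Borel set $I$, the variable $\nu(I)$ is distributed as a sum of independent Bernoulli variables \cite[Section 4.2]{AGZ}. Hence $\|\nu(I)\|_{L^q(\P)}\le C_q(1+\E\nu(I))$.
\end{enumerate}
The first three give $\|\xi(f)\|_{L^q(\P)}\le C_q\|f'\|_\infty$. Define
$$\Omega=\{\|\xi\|\le R/2,\ \max|s_i|\le2+N^{-1/4}\},\qquad\Omega'=\{\|\xi\|\le2R,\ \max|s_i|\le3\}.$$
Then $\chi=1$ near $\Omega$, and $\chi$ is supported in $\Omega'$. By Minkowski's and Markov's inequalities,
\begin{equation}\label{eq:moments}
\E\|\xi\|^q\le C_q,\qquad\P(\Omega^c)=O(N^{-\infty}).
\end{equation}
If $\xi$ is supported in $[-3,3]$ and $M$ is a smooth kernel in $r\le3$ variables, Sobolev duality gives
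\begin{equation}\label{eq:dual}
|M(\xi,\dots,\xi)|\le C\|M\|_{C^{3r}([-4,4]^r)}\|\xi\|^r .
\end{equation}

The transform $m(z)=\int(z-s)^{-1}\sigma(s)\dd s$ satisfies $m^2-zm+1=0$, and $|m|<1$ off $[-2,2]$. We set $r(z)=z-2m(z)=\sqrt{z^2-4}$. On $(-2,2)$ one has $2\pv\int(s-t)^{-1}\sigma(t)\dd t=s$. For a smooth function $h$, let
$$\D h(s)=sh(s)-2h^{[1]}(s,\sigma).$$
Since $h^{[1]}(\sigma,\sigma)=\sigma(sh)$, we have
\begin{equation}\label{eq:SD}
h^{[1]}(\nu,\nu)-N\nu(sh)=-N\xi(\D h)+h^{[1]}(\xi,\xi).
\end{equation}

Let $P_k$ be the Chebyshev polynomials defined by $\sum_kP_k(s)z^k=(1-sz+z^2)^{-1}$. They are orthonormal for $\sigma$, and
\begin{equation}\label{eq:cheb}
P_{k-1}^{[1]}(s,t)=\sum_{i+j=k-2}P_i(s)P_j(t).
\end{equation}
For $k\ge1$, put
$$h_k(s)=k^{-1/2}P_{k-1}(s)\,\omega\big(k^2(|s|-2)\big),\qquad f_k=\D h_k .$$
By \eqref{eq:cheb}, $f_k(2\cos\varphi)=2k^{-1/2}\cos k\varphi$. By Markov's inequality for polynomials, $\|h_k\|_{C^j}\le C_jk^{2j+1}$. For a real sequence $\alpha$ we write
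$$|\alpha|^2=\sum\alpha_k^2,\quad|\alpha|_*=\sum k^{15}|\alpha_k|,\quad h_\alpha=\sum\alpha_kh_k,\quad f_\alpha=\D h_\alpha,\quad\tau_\alpha(s)=s+\frac{h_\alpha(s)}N .$$
Thus $\|h_\alpha\|_{C^7}\le C|\alpha|_*$. If $|\alpha|_*\le N^{1/4}$, then $\tau_\alpha$ is a diffeomorphism at distance $O(N^{-3/4})$ from the identity in $C^1$. It acts on configurations coordinatewise.

\begin{lemma}\label{lem:shift}
Uniformly for $|\alpha|_*\le N^{1/4}$ and $\bs\in\Omega'$,
$$\Phi(\tau_\alpha\bs)^2\prod_i\tau_\alpha'(s_i)=\Phi(\bs)^2\exp\Big(-\xi(f_\alpha)-\tfrac12|\alpha|^2+O(N^{-1/4})\Big).$$
\end{lemma}

\begin{proof}
With $h=h_\alpha$, the exponent is exactly
$$\iint\log\big(1+N^{-1}h^{[1]}\big)\dd\nu\dd\nu-\nu(sh)-\frac{\nu(h^2)}{2N}.$$
We expand the logarithm to second order, with error $O(|\alpha|_*^3/N)$. By \eqref{eq:SD} and \eqref{eq:dual}, the terms linear in $h$ give $-\xi(f_\alpha)+O(|\alpha|_*R^2/N)$. The quadratic terms give
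$$-\tfrac12\big[(h^{[1]})^2(\sigma,\sigma)+\sigma(h^2)\big]+O(|\alpha|_*^2R/N).$$
By \eqref{eq:cheb}, the bracket equals $\sum_k\alpha_k^2\big(\frac{k-1}k+\frac1k\big)=|\alpha|^2$.
\end{proof}

\subsection{Reduction to the semicircle density}
After subtracting $\mu$ and dividing by the constant $(N\hbar)^2$, the one-body operator becomes $-N^{-2}\partial^2+V_1$, with $V_1=-\pi^2\varrho^2$ on $[x_-,x_+]$. Define $\zeta:[x_-,x_+]\to[-2,2]$ by $\int_{-2}^{\zeta(x)}\sigma=\int_{x_-}^x\varrho$.

By \ref{A2}, the mass of $\varrho$ between an endpoint and a nearby point at distance $d$ is $d^{3/2}$ times a smooth positive function. The same is true of $\sigma$. Taking powers $2/3$, we see that $\zeta$ is smooth on $[x_-,x_+]$ with $\zeta'>0$. We extend it to a smooth diffeomorphism of $\R$ with $\zeta'=1$ outside a compact set.

The unitary change of variable $s=\zeta(x)$ turns the one-body operator into
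\begin{equation}\label{eq:H}
H=-N^{-2}\partial A\partial+W+N^{-2}U .
\end{equation}
Here $A\circ\zeta=\zeta'^2$, $W\circ\zeta=V_1$, and $U$ is smooth with compact support. Since $\varrho=(\sigma\circ\zeta)\zeta'$, the smooth function
$$W^\flat=W-A\cdot(s^2/4-1)$$
vanishes on $[-2,2]$. Outside any neighbourhood of $[-2,2]$, $W$ has a positive lower bound.

Call this operator $H_1$, and let $H_0=-N^{-2}\partial^2+s^2/4-1$. For $\beta\in[0,1]$, the operator $H_\beta=(1-\beta)H_0+\beta H_1$ has the form \eqref{eq:H}, with $A>0$ and with the same properties of $W^\flat$, $W$ and $U$. \emph{In the rest of this section $H=H_\beta$, and all constants are uniform in $\beta$.} We denote by $\HH$ the sum of $N$ copies of $H$, acting on antisymmetric functions. Its ground state is $\Phi$ for $\beta=0$, with energy $-N/2$, and $\tPsi_N$ for $\beta=1$.

\subsection{The quadratic factor}
For $s\in[-2,2]$, set
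$$T=\int_{-2}^2\frac{\dd t}{A\sigma},\qquad\vartheta(s)=\frac\pi T\int_{-2}^s\frac{\dd t}{A\sigma},\qquad g=-2\cos\vartheta .$$
For $\beta=1$, this $T$ is the constant in \eqref{eq:theta} and $\theta=\vartheta\circ\zeta$. Differentiation gives
\begin{equation}\label{eq:g}
A\sigma g'=\frac{2\pi}T\sin\vartheta=\frac{2\pi^2}T\,\sigma\circ g .
\end{equation}
In the variable $s=-2\cos\varphi$ we have $\mathrm d\vartheta/\mathrm d\varphi=2\pi^2/(TA)$. So $\cos\vartheta$ extends to a smooth, even, $2\pi$-periodic function of $\varphi$. It follows that $g$ is smooth on $[-2,2]$, with $g'=\frac{\sin\vartheta}{\sin\varphi}\frac{\mathrm d\vartheta}{\mathrm d\varphi}>0$ up to the endpoints.

A cosine expansion of the smooth function $\log g^{[1]}$ gives
\begin{equation}\label{eq:B}
\log g^{[1]}(s,t)=B(s,t)+b_0(s)+b_0(t)\quad\text{on }[-2,2]^2,\qquad B(s,t)=\sum_{j,k\ge1}b_{jk}f_j(s)f_k(t),
\end{equation}
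for some function $b_0$. The symmetric matrix $b=(b_{jk})$ depends continuously on $\beta$, and its entries decay faster than any power of $j+k$, uniformly in $\beta$. The series therefore defines a smooth kernel $B$ on $\R^2$. We define $\Xi_N$ by \eqref{eq:Xi}.

\begin{lemma}\label{lem:gauss}
There exist $p>1$ and a centered Gaussian sequence $\alpha$, with expectation denoted by $\E_\alpha$, such that $\E_\alpha e^{|\alpha|^2/2}\le C$ and
\begin{equation}\label{eq:HS}
e^{pB(\xi,\xi)}\le C+\E_\alpha\big[e^{-\xi(f_\alpha)};\,|\alpha|_*\le N^{1/4}\big]
\end{equation}
for every signed measure $\xi$ on $[-3,3]$ with $\|\xi\|\le2R$. Moreover,
\begin{equation}\label{eq:Lp}
\E\big[\ind_{\Omega'}e^{pB(\xi,\xi)}\big]\le C\qquad\text{and}\qquad D_N\ge c .
\end{equation}
\end{lemma}

\begin{proof}
Let $v\in\ell^2$ be an eigenvector of $b$ with eigenvalue $\lambda\ne0$. Its entries decay rapidly. Let $\psi$ be the image of the measure $\pi^{-1}\sum_k\sqrt k\,v_k\cos(k\varphi)\dd\varphi$ on $[0,\pi]$ under $s=2\cos\varphi$. It has mass zero, and $\psi(f_k)=v_k$. The classical expansion $-\log|s-t|=\frac12\sum_kf_k(s)f_k(t)$ on $[-2,2]^2$ and \eqref{eq:B} give
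$$\big(\tfrac12-\lambda\big)|v|^2=-\iint\log|g(s)-g(t)|\,\psi(\mathrm ds)\,\psi(\mathrm dt).$$
The right side is the logarithmic energy of a nonzero measure of mass zero, so it is positive. By compactness of $b$ and continuity in $\beta$, the spectrum of $b$ stays below $\frac12-c$.

Let $b_+$ be the positive part of $b$, and choose $p>1$ such that $\Gamma=2pb_+$ has norm at most $1-c$. The entry $\Gamma_{kk}$ is at most $2p$ times the norm of the $k$th column of $b$, so the entries of $\Gamma$ decay rapidly. Let $\alpha$ be Gaussian with covariance $\Gamma$. Then $\E_\alpha e^{|\alpha|^2/2}=\det(1-\Gamma)^{-1/2}\le C$. The $L^q$ norms of $|\alpha|_*$ are $O(\sqrt q)$, so $|\alpha|_*$ has Gaussian tails.

By \eqref{eq:dual}, $|\xi(f_k)|\le CRk^{15}$. The inequality $2pb\le\Gamma$ extends by truncation to sequences of polynomial growth. Hence
$$e^{pB(\xi,\xi)}\le\exp\Big(\tfrac12\sum_{j,k}\Gamma_{jk}\xi(f_j)\xi(f_k)\Big)=\E_\alpha e^{-\xi(f_\alpha)} .$$
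If $|\alpha|_*>N^{1/4}=R^2$, then $|\xi(f_\alpha)|\le C|\alpha|_*^{3/2}$. This event contributes at most a constant, which proves \eqref{eq:HS}.

Integrating Lemma \ref{lem:shift} over $\Omega'$ gives $\E[\ind_{\Omega'}e^{-\xi(f_\alpha)}]\le2e^{|\alpha|^2/2}$ for $|\alpha|_*\le N^{1/4}$. The first bound in \eqref{eq:Lp} follows. For the second, \eqref{eq:moments} shows that with probability at least $1/2$ we have $\chi=1$ and $\|\xi\|\le C$.
\end{proof}

\subsection{The local energy}

\begin{prop}\label{prop:energy}
There is a number $\EE=\EE_N(\beta)$, continuous in $\beta$ and equal to $-N/2$ at $\beta=0$, such that $\|(\HH-\EE)\Xi_N\|_2\le CN^{-2}$.
\end{prop}

\begin{proof}
\emph{Step 1: an exact formula.} Let $S_i=\sum_{j\ne i}(s_i-s_j)^{-1}$. Then $\partial_i\Phi/\Phi=S_i-Ns_i/2$, and
$$\frac{\partial_i^2\Phi}\Phi=\sum_{\substack{j,k\ne i\\ j\ne k}}\frac1{(s_i-s_j)(s_i-s_k)}-Ns_iS_i+\frac{N^2s_i^2}4-\frac N2 .$$
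By symmetrization,
\begin{align}
2\sum_ih(s_i)S_i&=h^{[1]}(\nu,\nu)-\nu(h'),\label{eq:sym}\\
\sum_{i,j,k\text{ distinct}}\frac{A(s_i)}{(s_i-s_j)(s_i-s_k)}&=\frac13A^{[2]}(\nu,\nu,\nu)-\sum_iA'(s_i)S_i-\frac16\nu(A'').\notag
\end{align}
The second line uses $A^{[2]}(s,s,t)+A^{[2]}(s,t,t)=(A')^{[1]}(s,t)$. Taking $h=sA$ in the first line, we obtain
$$\frac1\Phi\sum_i\partial_i\big(A(s_i)\partial_i\Phi\big)=\frac13A^{[2]}(\nu,\nu,\nu)-\frac N2(sA)^{[1]}(\nu,\nu)+\frac{N^2}4\nu(s^2A)-\frac16\nu(A'').$$

Now let $F=\frac12B(\xi,\xi)$, $\phi(s)=B(s,\xi)$ and $h=A\phi'$. Then $\partial_iF=\phi'(s_i)$, and
$$\partial_i\big(A(s_i)\partial_iF\big)=h'(s_i)+A(s_i)\,\partial_1\partial_2B(s_i,s_i).$$
Put $U_1(s)=U(s)+A''(s)/6-A(s)\,\partial_1\partial_2B(s,s)$. The product rule, \eqref{eq:sym} and \eqref{eq:SD} give
\begin{multline}\label{eq:exact}
\frac{\HH(e^F\Phi)}{e^F\Phi}=-\frac{A^{[2]}(\nu,\nu,\nu)}{3N^2}+\frac{(sA)^{[1]}(\nu,\nu)}{2N}-\nu(A)+\nu(W^\flat)\\
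+\frac{\xi(\D h)}N+\frac{\nu(U_1)-\nu(A\phi'^2)-h^{[1]}(\xi,\xi)}{N^2}.
\end{multline}
We insert $\nu=N\sigma+\xi$. By \eqref{eq:dual}, on $[-3,3]^N$ the right side equals
\begin{equation}\label{eq:expand}
\EE+\xi(L_A)+\frac{Q(\xi)}N+\nu(W^\flat)+O\Big(\frac{(1+\|\xi\|)^3}{N^2}\Big),
\end{equation}
where
\begin{align*}
\EE&=N\Big(-\tfrac13A^{[2]}(\sigma,\sigma,\sigma)+\tfrac12(sA)^{[1]}(\sigma,\sigma)-\sigma(A)\Big)+\frac{\sigma(U_1)}N,\\
L_A(s)&=-A^{[2]}(s,\sigma,\sigma)+(sA)^{[1]}(s,\sigma)-A(s),\\
Q(\xi)&=M_A(\xi,\xi)+\xi\big(\D(A\phi')\big)-\sigma(A\phi'^2),\\
M_A(s,t)&=\tfrac12(sA)^{[1]}(s,t)-A^{[2]}(s,t,\sigma).
\end{align*}
The number $\EE$ is continuous in $\beta$. For $\beta=0$ we have $A=1$, $U=0$ and $B=0$, so $\EE=-N/2$.

\emph{Step 2: the linear term vanishes.} The expressions $L_A$ and $M_A$ make sense for any smooth function $A$ and are linear in it. For $A(s)=(z-s)^{-1}$ they are
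$$L_A(s)=\frac{-m(z)^2+zm(z)-1}{z-s}=0,\qquad M_A(s,t)=\frac{r(z)}{2(z-s)(z-t)} .$$
Expanding at $z=\infty$ shows that $L_A=0$ for polynomials. By approximation, $L_A=0$ for every smooth $A$.

\emph{Step 3: the quadratic term vanishes on $[-2,2]$.} For a real function $\psi\in C_c^\infty(-2,2)$, let $\psi^*(s)=\pv\int\psi(t)(s-t)^{-1}\dd t$. We claim that
\begin{equation}\label{eq:M}
M_A(\psi,\psi)=\int A\sigma\,\big(\pi^2\psi^2-(\psi^*)^2\big).
\end{equation}
As in Step 2, it is enough to take $A(s)=(z-s)^{-1}$. The left side is then $\frac12r(z)\big(\int\psi(t)(z-t)^{-1}\dd t\big)^2$. This function is bounded and holomorphic off $[-2,2]$, and vanishes at infinity. Its boundary value from above is $i\pi\sigma(\psi^*-i\pi\psi)^2$. Stieltjes inversion gives \eqref{eq:M}.

Suppose now that $\int\psi=0$, and let $\phi=B(\cdot,\psi)$. On $(-2,2)$ we have $\D h=2(h\sigma)^*$, so that $\psi(\D h)=-2\int h\sigma\psi^*$. With \eqref{eq:M}, this gives
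$$Q(\psi)=\int A\sigma\,\big(\pi^2\psi^2-(\psi^*+\phi')^2\big).$$
Define $\psi_g$ by $\psi=(\psi_g\circ g)\,g'$. Differentiating \eqref{eq:B}, we get $\psi^*+\phi'=(\psi_g^*\circ g)\,g'$. We change variables using \eqref{eq:g}, and then apply \eqref{eq:M} with $A=1$, for which $M_A=\frac12$:
$$Q(\psi)=\frac{2\pi^2}T\int\sigma\,\big(\pi^2\psi_g^2-(\psi_g^*)^2\big)=\frac{\pi^2}T\Big(\int\psi_g\Big)^2=0 .$$

The quadratic form $Q$ has a smooth symmetric kernel $Q(s,t)$. On measures of mass zero, this kernel may be replaced by
$$Q^\flat(s,t)=Q(s,t)-Q(s,0)-Q(0,t)+Q(0,0).$$
By polarization and approximation of $\delta_s-\delta_0$, the function $Q^\flat$ vanishes on $[-2,2]^2$.

\emph{Step 4: conclusion.} The smooth functions $W^\flat$ and $Q^\flat$ vanish to infinite order on $[-2,2]$ and $[-2,2]^2$. So $\nu(W^\flat)$ and $Q(\xi)$ are $O(N^{-\infty})$ on $\Omega$, and \eqref{eq:expand} gives
$$|(\HH-\EE)\Xi_N|\le CN^{-2}(1+\|\xi\|)^3e^F|\Phi|\qquad\text{on }\Omega .$$

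Outside $\Omega$ we use the crude bound $|(\HH-\EE)\Xi_N|\le N^C\ind_{\Omega'}e^F|\Phi|$. To check it, note that \eqref{eq:exact} and the first two derivatives of $\chi$ and $F$ are $O(N^C)$ on $[-3,3]^N$. The only other term in the product rule is
$$\sum_iA(s_i)S_i\,\partial_i\chi=\sum_{i<j}\frac{A(s_i)\partial_i\chi-A(s_j)\partial_j\chi}{s_i-s_j}.$$
It is $O(N^C)$ by the mean value theorem, because each numerator changes sign when $s_i$ and $s_j$ are exchanged.

Let $q$ be the exponent conjugate to $p$. By H\"older's inequality, \eqref{eq:Lp} and \eqref{eq:moments},
$$\|(\HH-\EE)\Xi_N\|_2^2\le CN^{-4}\big(\E(1+\|\xi\|)^{6q}\big)^{1/q}+N^C\,\P(\Omega^c)^{1/q}\le CN^{-4}.\qedhere$$
\end{proof}

\subsection{Spectral gap and end of the proof}
Let $e_1<e_2<\cdots$ be the eigenvalues of $H$ below its essential spectrum. By Dirichlet--Neumann bracketing, for $|e|$ small the number of those below $e$ is
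$$\frac N\pi\int\sqrt{(e-W)_+/A}+o(N),$$
uniformly in $\beta$. The main term is strictly increasing in $e$ and equals $N$ at $e=0$. Hence $e_N$ and $e_{N+1}$ exist and tend to $0$, uniformly in $\beta$. The next lemma is a weak form of the Bohr--Sommerfeld rule. We prove it in order to have uniformity in $\beta$.

\begin{lemma}\label{lem:gap}
One has $e_{N+1}-e_N\ge c/N$.
\end{lemma}

\begin{proof}
Suppose that $\varepsilon=N(e_{N+1}-e_N)\to0$ along some sequence $(N,\beta_N)$. Let $u,v$ be the corresponding real normalized eigenfunctions. The derivative of $A(u'v-uv')$ is $N\varepsilon uv$, so $|u'v-uv'|\le CN\varepsilon$. The vectors $(u(0),u'(0)/N)$ and $(v(0),v'(0)/N)$ thus have determinant $O(\varepsilon)$. Hence some normalized combination $w$ of $u$ and $v$ satisfies $w(0)^2+N^{-2}w'(0)^2=O(\varepsilon)$. With $P=e_N-W-N^{-2}U$, it solves
\begin{equation}\label{eq:quasi}
-N^{-2}(Aw')'-Pw=f,\qquad\|f\|_2\le\varepsilon/N .
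\end{equation}

On a compact interval of $(-2,2)$ containing $0$ we have $P\ge c$. There the function $Y=N^{-2}(Aw')^2+APw^2$ satisfies
$$|Y'|=|(AP)'w^2-2Aw'f|\le CY+N^2f^2 .$$
By Gronwall's lemma, $w\to0$ locally uniformly on $(-2,2)$. Since $W(\pm2)=0$, it follows that $\int W_-w^2\to0$. Testing \eqref{eq:quasi} against $w$ then gives $N^{-2}\int Aw'^2+\int W_+w^2\to0$. So the probability measure $w^2\dd s$ concentrates at $\pm2$.

Let $j\in C_c^\infty(\R)$ satisfy $j(s)=s$ on $[-3,3]$. Testing \eqref{eq:quasi} against $2jw'$ gives
$$N^{-2}\int(Aj'-A'j)w'^2+\int(Pj)'w^2=2\int fjw' .$$
The first and last terms tend to zero. But $(Pj)'(\pm2)=-2A(\pm2)+o(1)$, so the middle term stays away from zero. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:state}]
The bottom $E(\beta)=e_1+\dots+e_N$ of the spectrum of $\HH$ is a simple eigenvalue. By Lemma \ref{lem:gap}, the rest of the spectrum lies above $E(\beta)+c/N$. By Proposition \ref{prop:energy}, $\EE$ is within $CN^{-2}$ of the spectrum. So for each $\beta$,
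$$\text{either}\quad|\EE-E|\le CN^{-2}\quad\text{or}\quad\EE-E\ge c/(2N).$$
The function $E(\beta)$ is an infimum of affine functions, indexed by normalized antisymmetric test functions. It is finite, concave and upper semicontinuous on $[0,1]$, hence continuous. Since $\EE=E$ at $\beta=0$, the first alternative holds for all $\beta$.

Take $\beta=1$. Then $\|(\HH-E)\Xi_N\|_2\le CN^{-2}$, so the component of $\Xi_N$ orthogonal to $\tPsi_N$ has norm $O(1/N)$. After choosing the sign, $\Theta=\Xi_N-\tPsi_N$ satisfies $\|\Theta\|_2\le C/N$. Since $E\le CN$ and $W+N^{-2}U\ge-C$,
$$cN^{-2}\|\nabla\Theta\|_2^2\le\langle\Theta,(\HH-E)\Xi_N\rangle+CN\|\Theta\|_2^2\le C/N .$$
The $L^p$ bound in the theorem follows from \eqref{eq:Lp}.
\end{proof}

\section{Proofs of Theorems \ref{th:kernel} and \ref{th:eig}}\label{sec:kernel}

From now on $\beta=1$, and $x,y$ denote points in the coordinate $s$. For $\Theta\in L^2(\R^N)$, set
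$$\gamma[\Theta](x,y)=N\int_{\R^{N-1}}|\Theta(x,\bs)\,\Theta(y,\bs)|\dd\bs .$$
The unitary change of variable by $\zeta$ turns $\gamma_N$ into $\gamma[\tPsi_N]$. By \eqref{eq:g}, it turns $K$ into
\begin{equation}\label{eq:Ktilde}
\widetilde K(x,y)=c_0\,\frac{\big(\sigma(x)g'(x)\,\sigma(y)g'(y)\big)^{1/4}}{|g(x)-g(y)|^{1/2}},\qquad x,y\in(-2,2),
\end{equation}
with $c_0$ as in \eqref{eq:riesz}. It is enough to prove both theorems for $\gamma[\tPsi_N]$ and $\widetilde K$.

\subsection{The harmonic trap}
Write $\gamma^0=\gamma[\Phi]$. The value $\gamma^0(x,x)$ is the maximum of $f(x)^2$ over unit vectors $f$ in the span of the first $N$ eigenfunctions of $H_0$. Such vectors satisfy $f(x)^2\le\|f\|_2\|f'\|_2\le N$. Hence
\begin{equation}\label{eq:diag}
\gamma^0(x,x)\le N .
\end{equation}

Let $\ell(z)=\int\log|z-s|\,\sigma(s)\dd s$, which equals $z^2/4-1/2$ on $[-2,2]$. Let
$$Z(z,w)=\E'\prod_{j=1}^{N-1}|z-s_j|\,|w-s_j|,$$
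where $\E'$ refers to $N-1$ points with density proportional to $\prod_{i<j}(s_i-s_j)^2\prod_ie^{-Ns_i^2/2}$. The explicit normalization of the GUE gives, for $x,y\in[-2,2]$,
\begin{equation}\label{eq:gZ}
\gamma^0(x,y)=c_N\,e^{-N\ell(x)-N\ell(y)}Z(x,y),\qquad c_N=\sqrt{\frac N{2\pi}}\,\frac{N^Ne^{-N}}{N!}\longrightarrow\frac1{2\pi}.
\end{equation}

We use the following case of \cite[Theorem 1]{Kra}; see also \cite{BWW} for the uniformity. For the $n\times n$ GUE with weight $e^{-ns^2/2}$, the mean of $\prod_j|x-s_j||y-s_j|$ is equivalent to
$$\sqrt{2n}\;\G(3/2)^4\,e^{n\ell(x)+n\ell(y)}\,\frac{(1-x^2/4)^{1/8}(1-y^2/4)^{1/8}}{|x-y|^{1/2}},$$
locally uniformly for distinct $x,y\in(-2,2)$. We take $n=N-1$ and rescale by $\sqrt{n/N}$. With the same uniformity, this gives
\begin{equation}\label{eq:Kra}
\frac{\gamma^0(x,y)}{\sqrt N}\longrightarrow c_0\,\frac{(\sigma(x)\sigma(y))^{1/4}}{|x-y|^{1/2}} .
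\end{equation}

\begin{prop}\label{prop:uniform}
If $|x|,|y|\le2-N^{-1/2}$, then $\gamma^0(x,y)\le C\sqrt N\,|x-y|^{-1/2}$.
\end{prop}

\begin{proof}
Let $\kappa_x=2-|x|$ and $\eta_x=\Lambda/(N\sqrt{\kappa_x})$, where $\Lambda\ge2$ is an absolute constant to be chosen. For large $N$ we have $1/N\le\eta_x\le\kappa_x$. For $t\ge0$, set
$$z=x+i(\eta_x+t),\qquad w=y+i(\eta_y+t).$$
Since the $s_j$ are real, $Z(x,y)\le Z(z,w)$. We estimate $Z(z,w)$ by letting $t$ decrease from $\infty$ to $0$. In Steps 1 and 2, the constants $c,C$ do not depend on $\Lambda$.

\emph{Step 1: the loop equation.} Let $\langle\cdot\rangle$ be the expectation obtained by biasing $\E'$ with $\prod_j|z-s_j||w-s_j|$. For $u\notin\R$, define
$$S(u)=\sum_j\frac1{u-s_j},\qquad\delta(u)=\langle S(u)\rangle-Nm(u),\qquad v(u)=\langle S(u)^2\rangle-\langle S(u)\rangle^2 .$$
The biased law is an orthogonal polynomial ensemble. Let $\Pi$ be its projection, onto the polynomials of degree less than $N-1$, and let $f$ be multiplication by $(u-s)^{-1}$. The variance of $S(u)$ is the squared Hilbert--Schmidt norm of $(1-\Pi)f\Pi$. This operator kills the polynomials which vanish at $u$, so it has rank at most one. Hence
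\begin{equation}\label{eq:var}
|v(u)|\le|\im u|^{-2}.
\end{equation}

Below, $a$ and $a'$ run over the list $z,\bar z,w,\bar w$, and $m_a=m(a)$. Integration by parts along the vector field $\sum_j(u-s_j)^{-1}\partial_j$ gives
$$\langle S(u)^2\rangle-Nu\langle S(u)\rangle+N(N-1)+\frac12\sum_a\langle S\rangle^{[1]}(u,a)=0 .$$
We use the identities $m^2-um+1=0$, $m'=-m/r$ and $m^{[1]}(u,a)=-m_um_a/(1-m_um_a)$. The equation becomes
\begin{equation}\label{eq:loop}
Nr(u)\big(\delta(u)-\delta_0(u)\big)=\delta(u)^2+v(u)+\frac12\sum_a\delta^{[1]}(u,a),
\end{equation}
where
$$\delta_0(u)=\frac{m'(u)}{m(u)}+\frac12\sum_a\frac{m'(u)\,m_a}{1-m(u)m_a}.$$
In the upper half-plane, $|r(u)|\ge\im u$, and $|m'|\le(1-|m|)/\im u$ by the Schwarz--Pick lemma. Thus $|\delta_0(u)|\le3/\im u$.

\emph{Step 2: a bootstrap.} Let $\Delta_z$ and $\Delta_w$ be the closed discs centered at $z$ and $w$, with radii $\frac12\im z$ and $\frac12\im w$. Put
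$$Y(t)=\max_{u\in\Delta_z\cup\Delta_w}|\delta(u)|\,\im u .$$
We claim that
\begin{equation}\label{eq:dd}
|\delta^{[1]}(u,a)|\le CY(\im u)^{-2}\qquad\text{for }u\in\Delta_z\cup\Delta_w .
\end{equation}
If $|u-a|\le\frac12|\im a|$, then $a\in\{z,w\}$, and \eqref{eq:dd} follows from the maximum principle on $\Delta_a$. Otherwise $|u-a|\ge\frac13\im u$, and
$$|\delta^{[1]}(u,a)|\le\frac Y{|u-a|}\Big(\frac1{\im u}+\frac1{|\im a|}\Big).$$
It remains to check that $|\im a|\,|u-a|\ge c(\im u)^2$. By symmetry, assume $u\in\Delta_z$. The inequality is clear if $|\im a|\ge\frac14\im z$. If not, then $a\in\{w,\bar w\}$, $t<\eta_x/3$ and $\kappa_y>16\kappa_x$. In this case $\im u\le2\eta_x$ and $|u-a|\ge\kappa_y-2\kappa_x\ge\kappa_y/2$. Therefore
$$2|\im a|\,|u-a|\ge\eta_y\kappa_y\ge\eta_x\kappa_x\ge\eta_x^2,$$
and \eqref{eq:dd} is proved.

On $\Delta_z$ we have $|r(u)|\ge\frac12|r(z)|\ge\frac12\sqrt{\kappa_x}$. By \eqref{eq:var}, \eqref{eq:loop} and \eqref{eq:dd},
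\begin{equation}\label{eq:err}
|\delta(u)-\delta_0(u)|\le\frac{C(1+Y)^2}{\Lambda}\,\frac{\eta_x}{(\im u)^2}\qquad(u\in\Delta_z).
\end{equation}
The same holds on $\Delta_w$ with $\eta_y$. It follows that $Y\le3+C(1+Y)^2/\Lambda$. Fix $\Lambda$ so large that $Y\le5$ implies $Y\le4$. For fixed $N$, the function $Y$ is continuous in $t$. As $t\to\infty$, $\delta(u)=-1/u+O(t^{-2})$ on both discs, so $\limsup Y\le1$. Hence $Y\le4$ for all $t\ge0$.

\emph{Step 3: integration.} Define
$$Z_0(z,w)=e^{N\ell(z)+N\ell(w)}\,|m_zm_w|\prod_{a,a'}|1-m_am_{a'}|^{-1/8},$$
where the product is over the sixteen ordered pairs. The Wirtinger derivatives are
$$\partial_z\log Z=\tfrac12\big(Nm(z)+\delta(z)\big),\qquad\partial_z\log Z_0=\tfrac12\big(Nm(z)+\delta_0(z)\big),$$
and similarly for $w$. Also $Z/Z_0\to1$ as $t\to\infty$. By \eqref{eq:err}, at $t=0$ we have
$$\Big|\log\frac Z{Z_0}\Big|\le C\int_0^\infty\Big(\frac{\eta_x}{(\eta_x+t)^2}+\frac{\eta_y}{(\eta_y+t)^2}\Big)\dd t\le C .$$

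Let $d(a,a')=|1-m_am_{a'}|\,|1-m_a\overline{m_{a'}}|$. The product in $Z_0$ equals $d(z,\bar z)^{-1/4}d(w,\bar w)^{-1/4}d(z,w)^{-1/2}$. Since $a=m_a+1/m_a$ and $|m_a-m_{a'}|\le|1-m_a\overline{m_{a'}}|$, we have $d(a,a')\ge|m_am_{a'}||a-a'|$. So at $t=0$,
$$Z_0(z,w)\le e^{N\ell(z)+N\ell(w)}(\eta_x\eta_y)^{-1/4}|x-y|^{-1/2}\le e^{N\ell(z)+N\ell(w)}\sqrt N\,|x-y|^{-1/2}.$$
Finally, $\partial_\eta\ell(x+i\eta)=-\im m\le|r|/2\le C\sqrt{\kappa_x}$ for $0<\eta\le\eta_x$. Thus $N\ell(z)\le N\ell(x)+C$, and likewise for $w$. We conclude with \eqref{eq:gZ}.
\end{proof}

\subsection{Proof of Theorem \ref{th:kernel}}
The next lemma turns closeness of wave functions into pointwise closeness of density matrices.

\begin{lemma}\label{lem:stab}
Let $\Theta_1,\Theta_2\in H^1(\R^N)$ be antisymmetric, and let $\varepsilon^2=4\|\Theta_2-\Theta_1\|_2\|\nabla(\Theta_2-\Theta_1)\|_2$. Then
$$\sup_{x,y}\big|\gamma[\Theta_2](x,y)-\gamma[\Theta_1](x,y)\big|\le\varepsilon^2+2\varepsilon\sup_x\gamma[\Theta_1](x,x)^{1/2}.$$
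\end{lemma}

\begin{proof}
Let $\Theta=\Theta_2-\Theta_1$ and $v(x)=\sqrt N\,\Theta(x,\cdot)\in L^2(\R^{N-1})$. The fermionic annihilation operator associated with $f$ has norm $\|f\|_2$, so $\|\int fv\|\le\|f\|_2\|\Theta\|_2$. Also $\int\|v'\|^2=\|\nabla\Theta\|_2^2$. Comparing $v(x)$ with its average over $[x,x+l]$, we get
$$\|v(x)\|\le l^{-1/2}\|\Theta\|_2+l^{1/2}\|\nabla\Theta\|_2 .$$
The best choice of $l$ gives $\|v(x)\|\le\varepsilon$. Since $\big||\Theta_2|-|\Theta_1|\big|\le|\Theta|$, the lemma follows from the Cauchy--Schwarz inequality.
\end{proof}

We now compute $\gamma[\Xi_N]$. For $\bs\in\R^{N-1}$, let $\xi_x$ and $\xi_y$ be the fluctuation measures of $(x,\bs)$ and $(y,\bs)$, and let $\bar\xi=(\xi_x+\xi_y)/2$. Consider the measure
$$\pi_{x,y}(\mathrm d\bs)=N\,\big|(\chi\Phi)(x,\bs)\,(\chi\Phi)(y,\bs)\big|\dd\bs .$$
The parallelogram identity reads
$$\tfrac12B(\xi_x,\xi_x)+\tfrac12B(\xi_y,\xi_y)=B(\bar\xi,\bar\xi)+\tfrac14\big(B(x,x)+B(y,y)-2B(x,y)\big).$$
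Let $\Upsilon(x,y)$ be the exponential of the last term. Then
\begin{equation}\label{eq:factor}
\gamma[\Xi_N](x,y)=\frac{\Upsilon(x,y)}{D_N}\int e^{B(\bar\xi,\bar\xi)}\dd\pi_{x,y}.
\end{equation}
We have $\Upsilon(x,x)=1$, and by \eqref{eq:B},
\begin{equation}\label{eq:Ups}
\Upsilon(x,y)=\frac{\big(g'(x)g'(y)\big)^{1/4}|x-y|^{1/2}}{|g(x)-g(y)|^{1/2}}\qquad\text{on }[-2,2]^2 .
\end{equation}

Apply Lemma \ref{lem:shift} to $(x,\bs)$ and to $(y,\bs)$, multiply the square roots, and integrate in $\bs$. With $\chi_\alpha=\chi\circ\tau_\alpha^{-1}\le1$, this gives
\begin{equation}\label{eq:laplace}
\int e^{-\bar\xi(f_\alpha)}\dd\pi_{x,y}=e^{|\alpha|^2/2+O(N^{-1/4})}\;\gamma[\chi_\alpha\Phi](\tau_\alpha x,\tau_\alpha y)\qquad(|\alpha|_*\le N^{1/4}).
\end{equation}

\subsubsection*{Upper bounds.}
Let $J=\{x:|x|\le2-2N^{-1/2}\}$. If $x,y\in J$, Proposition \ref{prop:uniform} applies to $\tau_\alpha x$ and $\tau_\alpha y$, whose distance is at least $|x-y|/2$. By \eqref{eq:HS} and \eqref{eq:laplace},
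\begin{equation}\label{eq:UI}
\int\big(1+e^{pB(\bar\xi,\bar\xi)}\big)\dd\pi_{x,y}\le C\sqrt N\,|x-y|^{-1/2}\qquad(x,y\in J).
\end{equation}
For $x=y\in\R$, the same argument with \eqref{eq:diag} gives the bound $CN$. Hence, by \eqref{eq:factor},
\begin{equation}\label{eq:dom}
\gamma[\Xi_N](x,y)\le C\sqrt N\,|x-y|^{-1/2}\quad(x,y\in J),\qquad\sup_x\gamma[\Xi_N](x,x)\le CN .
\end{equation}

\subsubsection*{The limit.}
Let $(x_N,y_N)\to(x,y)$, where $x\ne y$ lie in $(-2,2)$, and put $\pi_N=\pi_{x_N,y_N}/\gamma^0(x_N,y_N)$. Fix a finitely supported $\alpha$. The map $\tau_\alpha$ moves each point by $O(1/N)$, and so it changes $\|\xi\|$ by $O(1)$. Therefore $\chi_\alpha=1$ on $\Omega$, and
$$\|(1-\chi_\alpha)\Phi\|_2=O(N^{-\infty}),\qquad\|\nabla((1-\chi_\alpha)\Phi)\|_2\le N^C .$$
By Lemma \ref{lem:stab}, $\gamma[\chi_\alpha\Phi]=\gamma^0+O(N^{-\infty})$ uniformly. Now \eqref{eq:laplace} and \eqref{eq:Kra} yield
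$$\int e^{-\bar\xi(f_\alpha)}\dd\pi_N\longrightarrow e^{|\alpha|^2/2}.$$
So the mass of $\pi_N$ tends to $1$. Moreover, under $\pi_N$ the finite-dimensional distributions of $(\bar\xi(f_k))_k$ converge to those of a sequence $(G_k)$ of independent standard Gaussian variables.

Taking $f_\alpha=\pm k^{-15}f_k$ in \eqref{eq:laplace} and using Proposition \ref{prop:uniform}, we get $\int\bar\xi(f_k)^2\dd\pi_N\le Ck^{30}$ for all $k$. As $b$ decays rapidly, the tails of the series $B(\bar\xi,\bar\xi)=\sum b_{jk}\bar\xi(f_j)\bar\xi(f_k)$ are small in $L^1(\pi_N)$, uniformly in $N$. Hence $B(\bar\xi,\bar\xi)$ converges in law to $\sum b_{jk}G_jG_k$. Its exponential is uniformly integrable by \eqref{eq:UI}, so
$$\int e^{B(\bar\xi,\bar\xi)}\dd\pi_N\longrightarrow D,$$
where $D\in(0,\infty)$ is the mean of $\exp(\sum b_{jk}G_jG_k)$.

The same reasoning applies to $\xi$ under the measure $\chi^2\Phi^2\dd\bs$. Indeed, Lemma \ref{lem:shift} gives $\E[\chi^2e^{-\xi(f_\alpha)}]=e^{|\alpha|^2/2+o(1)}\E\chi_\al^2$ for the Laplace transforms, and \eqref{eq:Lp} gives uniform integrability. Thus $D_N\to D$ as well. Inserting these limits in \eqref{eq:factor}, and using \eqref{eq:Kra} and \eqref{eq:Ups}, we obtain
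\begin{equation}\label{eq:limXi}
N^{-1/2}\gamma[\Xi_N](x_N,y_N)\longrightarrow\widetilde K(x,y).
\end{equation}

Finally, apply Lemma \ref{lem:stab} to $\Xi_N$ and $\tPsi_N$. By Theorem \ref{th:state}, $\varepsilon=O(N^{-1/4})$. With \eqref{eq:dom}, this gives
$$\sup_{x,y}\big|\gamma[\tPsi_N](x,y)-\gamma[\Xi_N](x,y)\big|\le CN^{1/4}.$$
The sequence $(x_N,y_N)$ was arbitrary, so Theorem \ref{th:kernel} follows. \qed

\subsection{Proof of Theorem \ref{th:eig}}
We now follow the scheme of \cite[Section 5]{MNT}.

\subsubsection*{Convergence of operators.}
Let $\K_N=N^{-1/2}\gamma[\Xi_N]$, and let $\widetilde\K$ be the operator with kernel $\widetilde K$. By \eqref{eq:dom} and \eqref{eq:Ktilde}, the kernels of $\ind_J\K_N\ind_J$ and $\widetilde\K$ are supported in $[-2,2]^2$ and bounded by $C|x-y|^{-1/2}$. Fix $\varepsilon>0$. By the Schur test, their restrictions to $|x-y|\le\varepsilon$ have operator norm at most $C\sqrt\varepsilon$. On $|x-y|>\varepsilon$, their difference tends to zero in Hilbert--Schmidt norm, by \eqref{eq:limXi} and dominated convergence. Therefore $\widetilde\K$ is compact, and
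$$\|\ind_J\K_N\ind_J-\widetilde\K\|\longrightarrow0 .$$

Near the edges we use the trace. Let $q$ be conjugate to $p$. By \eqref{eq:Lp}, \ref{G4} and \ref{G1},
$$\|\ind_{J^c}\K_N\ind_{J^c}\|\le\frac1{\sqrt N}\int\nu(J^c)\,\Xi_N^2\le\frac C{\sqrt N}\|\nu(J^c)\|_{L^q(\P)}\le\frac{C(1+N\sigma(J^c))}{\sqrt N}\le CN^{-1/4}.$$
Since $\K_N$ is positive semidefinite, $\|\ind_J\K_N\ind_{J^c}\|^2$ is at most the product of the norms of the two diagonal blocks. Hence $\|\K_N-\widetilde\K\|\to0$.

View $|\Theta|$ as a Hilbert--Schmidt operator $X$ from $L^2(\R^{N-1})$ to $L^2(\R)$. Then $\gamma[\Theta]=NXX^*$. By Theorem \ref{th:state},
$$\|\gamma[\tPsi_N]-\gamma[\Xi_N]\|\le2N\|\tPsi_N-\Xi_N\|_2\le C .$$
Returning to the original coordinate, we conclude that $\|N^{-1/2}\gamma_N-\K\|\to0$.

\subsubsection*{Eigenvalues and spectral gap.}
The Fourier transform of $|u|^{-1/2}$ is positive. By \eqref{eq:riesz}, the quadratic form of $\K$ is therefore positive definite on $L^2(x_-,x_+)$, and $a_k>0$ for every $k$. The min-max principle gives
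$$\sup_k\big|N^{-1/2}\lambda_k(\gamma_N)-a_k\big|\le\|N^{-1/2}\gamma_N-\K\|\longrightarrow0 .$$

Let $f=f_+-f_-$ be a real eigenfunction of $\K$ for $a_1$. It is supported in $[x_-,x_+]$ and maximizes the Rayleigh quotient. So
$$4\langle f_+,\K f_-\rangle=\langle|f|,\K|f|\rangle-\langle f,\K f\rangle\le0 .$$
As $K>0$ on $(x_-,x_+)^2$, one of $f_\pm$ vanishes. Then $|f|=a_1^{-1}\K|f|>0$ almost everywhere on $(x_-,x_+)$. Two such eigenfunctions cannot be orthogonal, which proves that $a_1>a_2$.

The same identity shows that $\gamma_N$ has a nonnegative normalized eigenfunction $f_N$ for its largest eigenvalue. This eigenvalue is simple for large $N$. We have $\|(\K-a_1)f_N\|_2\to0$. Because $a_1$ is simple and isolated, $f_N$ converges to the nonnegative normalized eigenfunction of $\K$. \qed

\begin{thebibliography}{99}
\bibitem{AGZ} G. W. Anderson, A. Guionnet and O. Zeitouni. \emph{An Introduction to Random Matrices}. Cambridge University Press, 2010.
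\bibitem{BWW} N. Berestycki, C. Webb and M. D. Wong. Random Hermitian matrices and Gaussian multiplicative chaos. \emph{Probab. Theory Related Fields} 172, 2018.
\bibitem{BBG} J. M. Bogoya, A. B\"ottcher and S. M. Grudsky. Eigenvalues of Hermitian Toeplitz matrices with polynomially increasing entries. \emph{J. Spectr. Theory} 2, 2012.
\bibitem{BMP} P. Bourgade, K. Mody and M. Pain. Optimal local law and central limit theorem for $\beta$-ensembles. \emph{Comm. Math. Phys.} 390, 2022.
\bibitem{BrD} J. Breuer and M. Duits. Universality of mesoscopic fluctuations for orthogonal polynomial ensembles. \emph{Comm. Math. Phys.} 342, 2016.
\bibitem{BD} Y. Brun and J. Dubail. One-particle density matrix of trapped one-dimensional impenetrable bosons from conformal invariance. \emph{SciPost Phys.} 2, 012, 2017.
\bibitem{CF} T. Claeys and B. Fahs. Random matrices with merging singularities and the Painlev\'e V equation. \emph{SIGMA} 12, 031, 2016.
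\bibitem{CK} T. Claeys and I. Krasovsky. Toeplitz determinants with merging singularities. \emph{Duke Math. J.} 164, 2015.
\bibitem{DIK} P. Deift, A. Its and I. Krasovsky. Toeplitz matrices and Toeplitz determinants under the impetus of the Ising model: some history and some recent results. \emph{Comm. Pure Appl. Math.} 66, 2013.
\bibitem{DL1} A. Deleporte and G. Lambert. Universality for free fermions and the local Weyl law for semiclassical Schr\"odinger operators. \emph{J. Eur. Math. Soc.}, 2025.
\bibitem{DL2} A. Deleporte and G. Lambert. Central limit theorem for smooth statistics of one-dimensional free fermions. \emph{J. London Math. Soc.}, 2025.
\bibitem{FFGW} P. J. Forrester, N. E. Frankel, T. M. Garoni and N. S. Witte. Finite one-dimensional impenetrable Bose systems: occupation numbers. \emph{Phys. Rev. A} 67, 043607, 2003.
\bibitem{Gir} M. Girardeau. Relationship between systems of impenetrable bosons and fermions in one dimension. \emph{J. Math. Phys.} 1, 1960.
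\bibitem{GWT} M. D. Girardeau, E. M. Wright and J. M. Triscari. Ground-state properties of a one-dimensional system of hard-core bosons in a harmonic trap. \emph{Phys. Rev. A} 63, 033601, 2001.
\bibitem{GT} F. G\"otze and A. Tikhomirov. The rate of convergence for spectra of GUE and LUE matrix ensembles. \emph{Cent. Eur. J. Math.} 3, 2005.
\bibitem{HT} U. Haagerup and S. Thorbj{\o}rnsen. Random matrices with complex Gaussian entries. \emph{Expo. Math.} 21, 2003.
\bibitem{Joh} K. Johansson. On fluctuations of eigenvalues of random Hermitian matrices. \emph{Duke Math. J.} 91, 1998.
\bibitem{Kra} I. V. Krasovsky. Correlations of the characteristic polynomials in the Gaussian unitary ensemble or a singular Hankel determinant. \emph{Duke Math. J.} 139, 2007.
\bibitem{Len} A. Lenard. Momentum distribution in the ground state of the one-dimensional system of impenetrable bosons. \emph{J. Math. Phys.} 5, 1964.
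\bibitem{MNT} F. Merlev\`ede, J. Najim and P. Tian. Unbounded largest eigenvalue of large sample covariance matrices: Asymptotics, fluctuations and applications. arXiv:1802.01874, 2018.
\bibitem{Pap} T. Papenbrock. Ground-state properties of hard-core bosons in one-dimensional harmonic traps. \emph{Phys. Rev. A} 67, 041601, 2003.
\bibitem{PO} O. Penrose and L. Onsager. Bose--Einstein condensation and liquid helium. \emph{Phys. Rev.} 104, 1956.
\bibitem{RC} L. Reatto and G. V. Chester. Phonons and the properties of a Bose system. \emph{Phys. Rev.} 155, 1967.
\bibitem{RM} M. Rigol and A. Muramatsu. Universal properties of hard-core bosons confined on one-dimensional lattices. \emph{Phys. Rev. A} 70, 031603, 2004.
\bibitem{Shc} M. Shcherbina. Change of variables as a method to study general $\beta$-models: bulk universality. \emph{J. Math. Phys.} 55, 043504, 2014.
\bibitem{Wid} H. Widom. Asymptotic behavior of the eigenvalues of certain integral equations. \emph{Trans. Amer. Math. Soc.} 109, 1963.
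\end{thebibliography}

\end{document}
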